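\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\eps}{\epsilon}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Bounded cohomology of cubulated groups]{The bounded cohomology of a group acting properly and cocompactly on a CAT(0) cube complex in degrees at least twice the split rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the real bounded cohomology of a group $\Gamma$ acting properly and cocompactly on a CAT(0) cube complex with $r\ge1$ irreducible non-Euclidean factors.

We prove that it is infinite dimensional in degree $2r$. Hence a cubulated group is boundedly acyclic only if it is virtually abelian, and the vanishing range of Bucher and Monod for lattices in products of trees is sharp. In particular, the simple groups of Burger and Mozes have infinite dimensional bounded cohomology in degree four.

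We also embed $H^n_b(F_2)$ in $H_b^{n+2r-2}(\Gamma)$ for every $n\ge3$.
\end{abstract}
\maketitle

\section{Introduction}

We begin with the setting and the first result. A group $\Gamma$ is called cubulated if it acts properly and cocompactly by automorphisms on a CAT(0) cube complex $X$. After the inessential hyperplanes are removed, $X$ is the product of a Euclidean complex and of irreducible non-Euclidean complexes $X_1,\dots,X_r$. Following \cite{NS}, we call $r$ the split rank (see Section~\ref{sec:rank}). It is zero exactly when $\Gamma$ is virtually abelian.

We write $H^n_b(\Gamma)$ for bounded cohomology with trivial real coefficients, and $\overline H{}^n_b(\Gamma)$ for its quotient by the classes of seminorm zero. A group is boundedly acyclic if $H^n_b(\Gamma)=0$ for all $n\ge1$. Amenable groups have this property, and so do some finitely presented non-amenable groups \cite{FLM}. We decide which cubulated groups have it.

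\begin{thm}\label{thm:main}
Let $\Gamma$ act properly and cocompactly on a CAT(0) cube complex of split rank $r\ge1$. Then $\overline H{}^{2r}_b(\Gamma)$ is infinite dimensional.
\end{thm}

\begin{cor}
A cubulated group is either virtually abelian or has infinite dimensional bounded cohomology in some degree. In particular, it is boundedly acyclic if and only if it is virtually abelian.
\end{cor}

We describe what was known. For $r=1$ the theorem follows from the quasimorphisms of Bestvina and Fujiwara \cite{BF} and the rank rigidity theorem of Caprace and Sageev \cite{CS}. For a direct product of such groups one can take cross products (compare \cite{Lo}). For geodesically complete $X$ and a group preserving the factors, \cite[Theorem H]{CS} gives infinitely many independent quasimorphisms, with one exception. The exception is that $X$ is a product of trees and the closure of $\Gamma$ is doubly transitive on the boundary of each factor other than a line.

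In the exceptional case the known results are vanishing theorems. Using \cite{Mo}, Bucher and Monod \cite{BuM} proved that $H^n_b(\Gamma)=0$ for $0<n<2r$ when $\Gamma$ is an irreducible lattice in a product of $r$ such groups of tree automorphisms. This applies, with $r=2$, to the finitely presented simple groups of Burger and Mozes \cite{BMo}. To our knowledge no non-zero class of positive degree was known for these groups. Theorem~\ref{thm:main} shows that the vanishing stops at degree $2r$. Conversely, the vanishing theorem shows that $2r$ cannot be lowered in Theorem~\ref{thm:main}.

The difficulty lies in the irreducible case. Each factor $X_i$ carries the counting cocycles which go back to Brooks \cite{Br}, and which were developed for trees in \cite{MS} and for cube complexes in \cite{CFI} and \cite{BFL}. Their sums over $\Gamma$ may all have trivial class, so that the cup products of these sums are of no use. We take the cup product first, with one cocycle from each factor, and sum over $\Gamma$ afterwards.

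To detect the resulting classes we construct chains of bounded $\ell^1$-norm which are asymptotically cycles modulo $\Gamma$. They are obtained from four vertices in each factor by moving the vertices along independent random walks. The boundary disappears because bounded invariant bi-harmonic functions are constant. This is a form of the double ergodicity of Kaimanovich \cite{Ka} and of Burger and Monod \cite{BM}, a property which also underlies the vanishing results for products.

Our second result concerns the degrees above $2r$. Let $F_2$ be the free group of rank two.

\begin{thm}\label{thm:higher}
Let $\Gamma$ be as in Theorem~\ref{thm:main}. For every $n\ge3$ there is an injective linear map $H^n_b(F_2)\to H_b^{n+2r-2}(\Gamma)$.
\end{thm}

The space $H^3_b(F_2)$ is infinite dimensional \cite{So}, and hence so is $H_b^{2r+1}(\Gamma)$. Any non-vanishing result for $F_2$ in higher degrees, a subject treated in the recent preprint \cite{JD}, carries over in the same way. The case $r=1$ of Theorem~\ref{thm:higher} follows from the extension theorem of Frigerio, Pozzetti and Sisto \cite{FPS}, which we use in the proof. Theorem~\ref{thm:main} does not depend on it.

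The sections are arranged as follows. Section~\ref{sec:prelim} collects facts on cochains and cube complexes. In Section~\ref{sec:cocycles} we define the cocycles and the test chains, and state Propositions~\ref{prop:isolate} and~\ref{prop:cycles}. Sections~\ref{sec:pfmain} and~\ref{sec:pfhigher} derive the two theorems from these propositions, which are proved in Sections~\ref{sec:pfisolate} and~\ref{sec:pfcycles}.

\section{Cochains and cube complexes}\label{sec:prelim}

\subsection{Bounded cochains}
For a set $S$, an $n$-simplex is an element of $S^{n+1}$. Chains are finite real combinations of simplices, with the $\ell^1$-norm. Cochains are functions on simplices, with the supremum norm. The maps $\partial$ and $\delta$ are the usual ones.

We use two standard facts (see \cite[Chapter 4]{Fr}). If a group $\Lambda$ acts on $S$ with finite stabilizers and $V$ is a finite dimensional isometric representation of $\Lambda$, then the bounded equivariant $V$-valued cochains on $S$ compute $H^*_b(\Lambda;V)$ with its seminorm. Every class has an alternating representative. Also, a surjection of groups with amenable kernel induces an isometric isomorphism on $H^*_b$.

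\subsection{Products}
We write $\times$ for the shuffle product of chains (\cite[VIII.8]{Ma}). It takes chains on $S_1,\dots,S_r$ to a chain on $\prod S_i$. It is natural, associative and graded commutative, it satisfies the Leibniz rule, and its norm is bounded in terms of the degrees.

Let $u_i$ be an alternating cochain on $S_i$, and suppose that at most one $u_i$ has odd degree. Let $u$ be the cup product, in any order, of the pullbacks of the $u_i$ to $\prod S_i$. On normalized chains the Alexander--Whitney map is a left inverse of the shuffle map. Hence
\begin{equation}\label{eq:EZ}
\pr{u}{a_1\times\dots\times a_r}=\prod_i\pr{u_i}{a_i},
\end{equation}
where a pairing between different degrees is zero.

\subsection{Halfspaces}\label{sec:halfspaces}
All our cube complexes are CAT(0), locally finite and finite dimensional. We identify a complex with its set of vertices, equipped with the edge metric $d$. A halfspace is a set of vertices, and $h^*$ is the complement of $h$. The distance between two non-empty convex sets is the number of hyperplanes separating them. A family of pairwise transverse halfspaces has at most $\dim X$ elements.

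A halfspace $j$ \emph{cuts} a set if both $j$ and $j^*$ meet the set. For halfspaces $k$ and $h$ we write $k\Subset h$ if $k\subsetneq h$ and no halfspace cuts both $k$ and $h^*$. This is the strong separation of Behrstock and Charney \cite{BC}. It is equivalent to $h^*\Subset k^*$, and it persists when $k$ is made smaller or $h$ larger.

\begin{lem}\label{lem:const}
Let $k\Subset h$ and $z,z'\in h^*$. Then $d(z,j)-d(z',j)$ is the same for all non-empty subsets $j\subset k$.
\end{lem}
\begin{proof}
The number $d(z,x)-d(z',x)$ depends only on the position of $x$ relative to the hyperplanes separating $z$ from $z'$. These cut $h^*$, so they do not cut $k$. Thus the number is constant for $x\in k$.
\end{proof}

We will often use the following remark. Let a group act properly and cocompactly on $X'\times X''$, preserving the factors. Then the pointwise stabilizer of a non-empty finite subset of $X''$ acts properly and cocompactly on $X'$. This is clear for one vertex, and the general case follows from local finiteness.

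\subsection{Irreducible complexes}\label{sec:irred}
A complex is essential if each halfspace contains arbitrarily large balls. A cocompact complex is Euclidean if its automorphism group preserves a flat. In this paragraph $X$ is essential, irreducible and non-Euclidean, and $\Lambda$ acts on it properly and cocompactly. The following results are due to Caprace and Sageev \cite{CS}; see also \cite[\S2]{NS} for the first two.
\begin{enumerate}
\item[(a)] There are three pairwise disjoint halfspaces.
\item[(b)] For each halfspace $h$ there is $\lambda\in\Lambda$ with $\lambda h^*\subset h$.
\item[(c)] There are halfspaces $k_0\Subset h_0$.
\end{enumerate}
Statement (c) is the Irreducibility Criterion of \cite{CS}. It assumes that there is no fixed point at infinity, which follows from (b). Indeed, for a point at infinity there is a halfspace $h^*$ which eventually contains every ray to that point, and an element $\lambda$ as in (b) then moves the point.

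\begin{lem}\label{lem:move}
For any halfspaces $k$ and $h$ there is $\lambda\in\Lambda$ with $\lambda k\Subset h$. The group $\Lambda$ is not amenable.
\end{lem}
\begin{proof}
One of $k_0$, $h_0^*$ is not cut by $h$, and so lies in $h$ or in $h^*$. By (b), $h$ contains a translate of $k_0$ or of $h_0^*$. Again by (b), $k_0$ contains a translate of $k_0^*\supset h_0^*$, and $h_0^*$ contains a translate of $h_0$. So $h$ contains a translate of $h_0$. The same argument for $h_0^*\Subset k_0^*$ shows that $k^*$ contains a translate of $k_0^*$, that is, a translate of $k$ lies in $k_0$. This gives the first claim.

By the first claim, an invariant mean on $X$ would give every halfspace the same mass, namely $1/2$. This contradicts (a).
\end{proof}

\subsection{The split rank}\label{sec:rank}
Let $\Gamma$ act properly and cocompactly on $X$. By \cite{CS} and \cite[\S2]{NS} we may replace $X$ by an essential complex, and there is then an invariant decomposition $X=X_P\times X_E$. Here $X_E$ is Euclidean and $X_P=X_1\times\dots\times X_r$ is a product of irreducible non-Euclidean complexes, which $\Gamma$ may permute. Moreover $\Gamma$ has a subgroup $H_P\times H_E$ of finite index such that $H_P$ and $H_E$ act properly and cocompactly on $X_P$ and $X_E$, respectively. In particular $H_E$ is finitely generated and virtually abelian.

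The image of $H_E$ in $\Aut(X_P)$ is finite. To see this, suppose that an element of $H_E$ has an unbounded orbit in $X_P$. Then some power $b$ preserves the factors and satisfies $bh\subsetneq h$ for a halfspace $h$ of some $X_i$ (\cite[\S2]{CS}). For each $x\in X_i$ we have $b^{-n}x\in h^*$ for large $n$. But (b) gives $\lambda\in H_P$ with $\lambda h^*\subset h$, and then $b^{-n}\lambda x=\lambda b^{-n}x\in h$ for large $n$, a contradiction. So $H_E$ has finite orbits in $X_P$. A subgroup of finite index fixes a finite set meeting every $H_P$-orbit, and therefore acts trivially.

It follows that the image of $\Gamma$ in $\Aut(X_P)$ acts properly and cocompactly, and that the kernel is amenable. \emph{From now on we may and do assume that $X=X_1\times\dots\times X_r$.} We let $\Gamma_0\subset\Gamma$ be the subgroup of finite index which preserves each factor. By the remark in Section~\ref{sec:halfspaces}, Section~\ref{sec:irred} applies to each $X_i$.

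\section{Cocycles and test chains}\label{sec:cocycles}

\subsection{Admissible pairs}
An ordered pair $t=(j_0,j_1)$ of halfspaces of $X_i$ is \emph{admissible} if $j_0\Subset h$ and $j_1\Subset h^*$ for some halfspace $h$. Its length is $|t|=d(j_0,j_1)$. We set
\[
\theta_t(x,y)=1_{j_0}(x)1_{j_1}(y)-1_{j_1}(x)1_{j_0}(y),\qquad \omega_t=\delta\theta_t .
\]
The alternating cocycle $\omega_t$ takes the value $\pm1$ on a triple which has one vertex in $j_0$, one in $j_1$ and one in neither. It vanishes on all other triples. We use the same symbol for its pullback to $X$.

Let $Y(t)\subset X_i$ be the set on which the function $f_t(z)=\max(d(z,j_0),d(z,j_1))$ attains its minimum. The group $\Gamma$ acts on the set of admissible pairs of all the factors, compatibly with $|t|$, $\omega_t$ and $Y(t)$.

\begin{lem}\label{lem:mult}
Let $D=\dim X_i$. For each triple of vertices of $X_i$, there are at most $12D^2L$ admissible pairs $t$ of length $L$ for which $\omega_t$ is non-zero on the triple.
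\end{lem}
\begin{proof}
Let $t$ be such a pair and let $m$ be the median of the triple. Let $x\in j_0$ and $y\in j_1$ be vertices of the triple; there are six choices for $(x,y)$. The vertex $m$ lies on a geodesic from $x$ to $y$ and belongs to neither $j_0$ nor $j_1$. At the cost of a factor two we may assume that $m\in h$.

Let $j\supset j_0$ be a halfspace with $m\notin j$. Then $y\notin j$ by convexity. Since $j$ cuts $h$, it does not cut $j_1$, so $j_1\subset j^*$. This shows that $d(m,j_0)\le L$.

Two distinct halfspaces which contain $x$ and have the same positive distance from $m$ are not nested, hence are transverse. So there are at most $DL$ choices for $j_0$. Likewise at most $D$ halfspaces contain $y$ and have distance $L$ from a given $j_0$.
\end{proof}

\subsection{Test chains}\label{sec:test}
For $x=(x_1,x_2,x_3,x_4)\in X_i^4$ we set $\tau(x)=(x_1,x_2,x_4)-(x_1,x_2,x_3)$. Then
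\begin{equation}\label{eq:bdry}
\partial\tau(x)=(x_1,x_3)-(x_2,x_3)-(x_1,x_4)+(x_2,x_4).
\end{equation}
With the notation $\Delta_j(y,y')=1_j(y)-1_j(y')$, this gives
\begin{equation}\label{eq:pair}
\pr{\omega_t}{\tau(x)}=\Delta_{j_0}(x_1,x_2)\Delta_{j_1}(x_3,x_4)-\Delta_{j_1}(x_1,x_2)\Delta_{j_0}(x_3,x_4).
\end{equation}
A \emph{box} in $X_i^4$ is a product of four halfspaces.

Let $I$ be either $\{1,\dots,r\}$ or $\{2,\dots,r\}$. We write $X=X'\times X_I$, where $X_I=\prod_{i\in I}X_i$, so that $X'$ is a point or $X_1$. For $x=(x^i)\in\prod_{i\in I}X_i^4$, we let $\tau(x)$ be the shuffle product of the chains $\tau(x^i)$. For an $n$-simplex $\sigma$ of $X'$, the norm of $\sigma\times\tau(x)$ is at most a constant $B_n$ depending only on $n$ and $r$.

\subsection{Two propositions}
The first proposition provides test chains which single out one pair in each factor. The second turns test chains into approximate cycles. Their proofs are postponed to Sections~\ref{sec:pfisolate} and~\ref{sec:pfcycles}.

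\begin{prop}\label{prop:isolate}
There are vertices $o_i\in X_i$ and a number $R$ with the following property. Let $\Phi\subset\Gamma$ be finite. Then there are admissible pairs $s_i$ of $X_i$ and boxes $Q_i\subset X_i^4$ $(1\le i\le r)$, with $L=\sum_i|s_i|$ as large as we wish, such that the following hold for each $i$ and each admissible pair $t$ of $X_i$ with $|t|\le L$.
\begin{enumerate}
\item The number $w(t)=\pr{\omega_t}{\tau(x)}$ is independent of $x\in Q_i$, and $w(s_i)=1$.
\item If $w(t)\ne0$, then $|t|\ge|s_i|$. If in addition $|t|=|s_i|$, then $Y(t)=Y(s_i)$, and this set lies in the ball $B(o_i,R)$.
\item If $t=\gamma s_{i'}$ for some $\gamma\in\Phi$ and some $i'$, then $w(t)\ge0$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:cycles}
Let $I$ be as in Section~\ref{sec:test}, let $Q_i\subset X_i^4$ $(i\in I)$ be boxes, and let $\eps>0$. There are finitely supported probability measures $\mu_N$ $(N\ge1)$ on $\prod_{i\in I}X_i^4$ such that, with $\tau_N=\int\tau(x)\,d\mu_N(x)$, the following hold.
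\begin{enumerate}
\item We have $\mu_N(\prod_{i\in I}Q_i)\ge1-\eps$.
\item There is a finite subset of $X_I$ whose pointwise stabilizer in $\Gamma_0$ preserves every $\mu_N$.
\item For each bounded $\Gamma$-invariant cochain $\beta$ on $X$ and each simplex $\sigma$ of $X'$, we have $\pr{\beta}{\sigma\times\partial\tau_N}\to0$ as $N\to\infty$.
\end{enumerate}
\end{prop}

We record a consequence of Proposition~\ref{prop:isolate}~(2). For $\gamma\in\Gamma$ permuting the factors indexed by $I$, set $w_I(\gamma)=\prod_{i\in I}w(\gamma s_i)$, and set $Y_I=\prod_{i\in I}Y(s_i)\subset X_I$. Then
\begin{equation}\label{eq:stab}
w_I(\gamma)\ne0\quad\Longrightarrow\quad\gamma Y_I=Y_I .
\end{equation}
Indeed, each $\gamma s_i$ is then at least as long as the chosen pair of the factor in which it lies. The sums of the lengths agree, so equality holds for every $i\in I$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:pfmain}

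\subsection{The cocycles}
Let $o=(o_i)\in X$, and let $\Phi$ be the finite set of $\gamma\in\Gamma$ with $d(\gamma o,o)\le2rR$. Take $s=(s_i)$ and $(Q_i)$ as in Proposition~\ref{prop:isolate}, and let $I=\{1,\dots,r\}$. Since $Y_I\subset B(o,rR)$, the stabilizer of $Y_I$ is contained in $\Phi$. In particular the stabilizer of $s$ is finite. We set
\[
c_s=\sum_{\gamma\in\Gamma}\omega_{\gamma s_1}\cup\dots\cup\omega_{\gamma s_r}.
\]
By Lemma~\ref{lem:mult}, the number of terms which are non-zero on a given simplex is uniformly bounded. Hence $c_s$ is a bounded $\Gamma$-invariant cocycle of degree $2r$.

Let $x\in\prod Q_i$. By \eqref{eq:EZ} we have $\pr{c_s}{\tau(x)}=\sum_\gamma w_I(\gamma)$. By \eqref{eq:stab} only elements of $\Phi$ contribute. Their contributions are non-negative, and the identity contributes $1$. So $\pr{c_s}{\tau(x)}$ is a number $m_s\ge1$ independent of $x$.

Let $s'$ be another system given by Proposition~\ref{prop:isolate}, of smaller total length. For each $\gamma$, some $\gamma s'_i$ is shorter than the member of $s$ in the same factor. So $\pr{c_{s'}}{\tau(x)}=0$ by Proposition~\ref{prop:isolate}~(2).

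\subsection{Linear independence}
Choose a sequence of systems with strictly increasing total lengths. Let $c$ be a non-trivial finite linear combination of the corresponding cocycles. It suffices to show that the class of $c$ has positive seminorm.

Let $s$ be the longest system occurring in $c$, and let $(Q_i)$ be its boxes. By the previous paragraph, $\pr{c}{\tau(x)}$ takes a constant value $m\ne0$ on $\prod Q_i$. Apply Proposition~\ref{prop:cycles}. By (1) we have
\[
|\pr{c}{\tau_N}-m|\le2\eps B_0\|c\|.
\]
Let $\beta$ be a bounded invariant cochain of degree $2r-1$. By (3) we have $\pr{\delta\beta}{\tau_N}\to0$. Since $\|\tau_N\|\le B_0$, it follows that
\[
B_0\|c+\delta\beta\|\ge|m|-2\eps B_0\|c\| .
\]
As $\eps$ and $\beta$ are arbitrary, the class of $c$ has seminorm at least $|m|/B_0$. \qed

\section{Proof of Theorem~\ref{thm:higher}}\label{sec:pfhigher}

\subsection{Extension from a free subgroup}
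Let $\Lambda$ act properly and cocompactly on $X_1$. It contains a rank one isometry (\cite[Theorem C]{CS}) and is not amenable. Hence it is acylindrically hyperbolic (\cite[\S8]{Os}). We need the following results.
\begin{itemize}
\item The group $\Lambda$ has a largest finite normal subgroup $K=K(\Lambda)$, and a hyperbolically embedded subgroup $F'\times K$ with $F'\cong F_2$ (\cite[Theorem 6.14]{DGO}).
\item Every non-cyclic subgroup of $F'$ contains a subgroup $F\cong F_2$ which is malnormal in $F'$ (\cite[Theorem C]{Kap}). Such an $F$ is hyperbolically embedded in $F'$ (\cite[Theorem 7.11]{Bo} and \cite[Proposition 4.28]{DGO}).
\item Let $H$ be hyperbolically embedded in $G$, let $V$ be an isometric representation of $G$, and let $n\ge2$. Then every class in $H^n_b(H;V)$ which vanishes in $H^n(H;V)$ is the restriction of a class in $H^n_b(G;V)$ (\cite[Theorems 1.1 and 4.2]{FPS}).
\end{itemize}

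\begin{lem}\label{lem:extend}
Let $V$ be a finite dimensional orthogonal representation of $\Lambda$ with finite image, and let $v\in V^K$. There is a subgroup $F\cong F_2$ of $\Lambda$, acting trivially on $V$, such that for all $n\ge2$ and $a\in H^n_b(F)$ the class $a\otimes v$ is the restriction of a class in $H^n_b(\Lambda;V)$.
\end{lem}
\begin{proof}
Take $F$ as above inside the kernel of the action of $F'$ on $V$. The ordinary cohomology of $F$ and of $F'\times K$ with coefficients in a real representation vanishes in degrees at least two. So we can extend $a\otimes v$ to $H^n_b(F';V^K)$, pull it back to $H^n_b(F'\times K;V)$, and extend it to $\Lambda$.
\end{proof}

\subsection{The cocycles}
Let $I=\{2,\dots,r\}$, and let $\Gamma_1\subset\Gamma$ be the stabilizer of the factor $X_1$. For a non-empty finite set $Y\subset X_I$, its stabilizer $\Lambda_Y$ in $\Gamma_1$ acts properly and cocompactly on $X_1$. Let $\Phi$ be the union of the groups $K(\Lambda_Y)$, where $Y$ runs over the non-empty subsets of $\prod_{i\in I}B(o_i,R)$. This is a finite set, and we apply Proposition~\ref{prop:isolate} to it.

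Put $\Lambda=\Lambda_{Y_I}$ and $K=K(\Lambda)\subset\Phi$. Let $\Lambda_s$ be the group of elements of $\Gamma$ which fix $s_i$ for all $i\in I$. It lies in $\Lambda$. It has finite index there, since it contains the pointwise stabilizer in $\Gamma_0$ of a finite subset of $X_I$.

Let $V$ be the space of functions on $\Lambda/\Lambda_s$, and let $v\in V^K$ be the characteristic function of $K\Lambda_s/\Lambda_s$. Define a linear form on $V$ by
\[
\ell(f)=\sum_{\gamma\in\Lambda/\Lambda_s}w_I(\gamma)f(\gamma).
\]
We have $\ell(v)\ge1$ by Proposition~\ref{prop:isolate}~(1) and~(3).

Let $F$ be as in Lemma~\ref{lem:extend} and let $a\in H^n_b(F)$. Choose an alternating bounded $\Lambda$-equivariant $V$-valued cocycle $A$ on $X_1$ whose class restricts to $a\otimes v$. By making the choice on a basis, we may assume that $A$ depends linearly on $a$. Let $\alpha(\sigma)$ be the value of $A(\sigma)$ at the trivial coset. Then $\alpha$ is $\Lambda_s$-invariant and $A(\sigma)(\gamma)=\alpha(\gamma^{-1}\sigma)$. We pull $\alpha$ back to $X$ and set
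\[
c_a=\sum_{\gamma\in\Gamma/\Lambda_s}\gamma\,(\alpha\cup\omega_{s_2}\cup\dots\cup\omega_{s_r}).
\]
A coset is determined by the pairs $\gamma s_2,\dots,\gamma s_r$. So Lemma~\ref{lem:mult} shows that $c_a$ is a bounded $\Gamma$-invariant cocycle of degree $n+2r-2$.

Let $\sigma$ be an $n$-simplex of $X_1$ and let $x\in\prod_{i\in I}Q_i$. As $n\ne2$, formula \eqref{eq:EZ} shows that only elements of $\Gamma_1$ contribute to $\pr{c_a}{\sigma\times\tau(x)}$. By \eqref{eq:stab} only elements of $\Lambda$ do. Hence
\begin{equation}\label{eq:slant}
\pr{c_a}{\sigma\times\tau(x)}=\ell(A(\sigma)).
\end{equation}

\subsection{Injectivity}
Suppose that $c_a=\delta\beta$ with $\beta$ bounded and $\Gamma$-invariant. For $\eps>0$ take $\tau_N$ as in Proposition~\ref{prop:cycles}. Define $(n-1)$-cochains on $X_1$ by $b_N(\sigma)=\pr{\beta}{\sigma\times\tau_N}$. Their norms are at most $B_{n-1}\|\beta\|$. The group $F$ preserves $Y_I$, and so has finite orbits in $X_I$. By part (2) of the proposition, one subgroup $F_\eps\subset F$ of finite index fixes all the $b_N$.

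Let $b$ be a pointwise limit of a subsequence of $(b_N)$. The Leibniz rule and part (3) give $\delta b_N(\sigma)-\pr{c_a}{\sigma\times\tau_N}\to0$ for each $n$-simplex $\sigma$. Together with part (1) and \eqref{eq:slant}, this gives
\[
\|\delta b-\ell\circ A\|\le2\eps B_n\|c_a\| .
\]
The cocycle $\ell\circ A$ is $F$-invariant. Averaging $b$ over $F/F_\eps$, we obtain an $F$-invariant cochain which satisfies the same inequality and has norm at most $B_{n-1}\|\beta\|$.

This last bound does not depend on $\eps$. A pointwise limit along a sequence $\eps\to0$ is therefore a bounded $F$-invariant primitive of $\ell\circ A$. The class of $\ell\circ A$ in $H^n_b(F)$ is $\ell(v)a$, so $a=0$. Thus $a\mapsto[c_a]$ is injective. \qed

\section{Proof of Proposition~\ref{prop:isolate}}\label{sec:pfisolate}

\subsection{A binary family of halfspaces}\label{sec:binary}
We work in one factor $X_i$ and omit the index $i$. By Section~\ref{sec:irred}~(a) there are disjoint halfspaces $h_0,h_1$ contained in a halfspace $U$. Fix a vertex $o\notin U$. By Lemma~\ref{lem:move} there are automorphisms $a_0,a_1$ with $a_eU\Subset h_e$ for $e=0,1$. For a word $u=e_1\cdots e_n$ in the letters $0,1$, put $a_u=a_{e_1}\cdots a_{e_n}$ and $U_u=a_uU$. Then $U_{ue}\Subset U_u$ and $U_{u0}\cap U_{u1}=\emptyset$. Every pair of halfspaces $j_0\subset U_0$, $j_1\subset U_1$ is admissible.

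\begin{lem}
There are constants $C$ and $\kappa$ such that, for every non-empty word $u$, every pair $t=(j_0,j_1)$ of halfspaces $j_e\subset U_e$ and every vertex $z$, we have
\begin{gather}
1\le d(o,U_{ue})-d(o,U_u)\le C,\label{eq:step}\\
|t|=d(o,j_0)+d(o,j_1)+\kappa,\label{eq:add}\\
f_t(z)\ge\min_e d(o,j_e)+d(o,z)-C.\label{eq:proper}
\end{gather}
\end{lem}
\begin{proof}
All three follow from Lemma~\ref{lem:const}. Write $u=u'e'$ with $e'$ a letter. Both $o$ and $a_{u'}o$ lie in $U_{u'}^*$. So the difference in \eqref{eq:step} does not change when $o$ is replaced by $a_{u'}o$, and it equals the positive integer $d(o,U_{e'e})-d(o,U_{e'})$.

For $x\in U_0$ and $y\in U_1$, the number $d(x,y)-d(o,x)-d(o,y)$ is independent of $x$, because $y,o\in h_0^*$. By symmetry it is independent of $y$. This gives \eqref{eq:add}.

Finally, $z\in h_e^*$ for some $e$. If $x\in U_e$ is nearest to $o$, then
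\[
d(z,j_e)-d(o,j_e)=d(z,x)-d(o,x)\ge d(o,z)-2d(o,U_e).
\]
This gives \eqref{eq:proper}.
\end{proof}

We choose one $C$ for all the factors and set $R=4C$.

\subsection{Limit points}
Let $\xi$ be an infinite word, with prefixes $\xi|n$. By \eqref{eq:step}, every halfspace $j$ of $X_i$ cuts $U_{\xi|n}^*$ for large $n$, and then it does not cut $U_{\xi|n+1}$. So exactly one of $j$, $j^*$ contains $U_{\xi|n}$ for all large $n$. We say that this one contains $\xi$.

Let $\mathcal H$ be the set of halfspaces of all the factors. We identify $\xi$ with the set of halfspaces of $X_i$ containing it. This embeds the infinite words continuously in the compact space $2^{\mathcal H}$, on which $\Gamma$ acts by homeomorphisms. For $p=(i,e)$, let $Z_p\subset2^{\mathcal H}$ be the Cantor set given by the infinite words for $X_i$ which begin with $e$.

Now let $\Phi$ be given. We may assume that $1\in\Phi$. We choose points $\zeta_p\in Z_p$ for the $2r$ indices $p$ such that for all $\gamma\in\Phi$:
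\begin{itemize}
\item $\gamma\zeta_q\ne\zeta_p$ whenever $q\ne p$;
\item if $\gamma\zeta_p=\zeta_p$, then $\gamma$ fixes pointwise a neighborhood of $\zeta_p$ in $Z_p$.
\end{itemize}
The points can be chosen one after another. At each step the first condition excludes finitely many points. The second excludes the boundaries of finitely many closed subsets of $Z_p$, and these are nowhere dense.

\subsection{The pairs and the boxes}
Let $\rho>R+C$ be large. By \eqref{eq:step}, for each $p=(i,e)$ there is a prefix $u_p$ of $\zeta_p$ such that $A_p=U_{u_p}$ satisfies $\rho\le d(o_i,A_p)\le\rho+C$. For large $\rho$ the following hold for all $\gamma\in\Phi$.
\begin{enumerate}
\item[(i)] If $\gamma\zeta_q\ne\zeta_p$, and $\gamma A_q$ and $A_p$ lie in the same factor, then $\gamma A_q\cap A_p=\emptyset$.
\item[(ii)] If $\gamma\zeta_p=\zeta_p$, then $\gamma$ fixes every point of $Z_p$ which begins with $u_p$.
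\end{enumerate}
For (i), note that some halfspace contains $\gamma\zeta_q$ while its complement contains $\zeta_p$.

Choose infinite words $\xi_p$ and $\eta_p$ which begin with $u_p00$ and $u_p01$. Let $J_p$ be the set of halfspaces $j\subset A_p$ which contain exactly one of them. It contains $U_{u_p00}$. Let $k_p\in J_p$ have the least distance from $o_i$. Then
\begin{equation}\label{eq:depth}
\rho\le d(o_i,k_p)\le\rho+3C .
\end{equation}
Exchanging the names if necessary, we assume that $k_p$ contains $\xi_p$. We set $s_i=(k_{i,0},k_{i,1})$ and $L=\sum|s_i|$. By \eqref{eq:add}, $L$ tends to infinity with $\rho$.

Let $E_i$ consist of the halfspaces $j$ of $X_i$ which satisfy $0<d(o_i,j)\le L-\kappa_i$ or have the form $\gamma k_q$ with $\gamma\in\Phi$. This set is finite by local finiteness. We set
\[
Q_i=U_{\xi_{i,0}|n}\times U_{\eta_{i,0}|n}\times U_{\xi_{i,1}|n}\times U_{\eta_{i,1}|n},
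\]
where $n$ exceeds the lengths of the words $u_p00$ and is so large that no element of $E_i$ cuts any of these four halfspaces.

\subsection{Verification of (1) and (2)}
Let $t=(j_0,j_1)$ be an admissible pair of $X_i$ with $|t|\le L$. Suppose that $\pr{\omega_t}{\tau(x)}\ne0$ for some $x\in Q_i$. Reversing $t$ only changes the sign of $\omega_t$. So by \eqref{eq:pair} we may assume that $j_0$ separates $x_1$ from $x_2$ and that $j_1$ separates $x_3$ from $x_4$.

The halfspace $j_0$ cuts $U_{u_{i,0}0}\Subset A_{i,0}$. Hence $j_0$ or $j_0^*$ lies in $A_{i,0}$. In the second case $j_0$ would contain $A_{i,1}$, which meets $j_1$; this is impossible. So $j_0\subset A_{i,0}$, and in the same way $j_1\subset A_{i,1}$. By \eqref{eq:add} both belong to $E_i$. Therefore the pairing is independent of $x\in Q_i$, and $j_e\in J_{i,e}$.

By the choice of $k_{i,e}$ we have $d(o_i,j_e)\ge d(o_i,k_{i,e})$. So \eqref{eq:add} gives $|t|\ge|s_i|$. Suppose that equality holds. Then $d(o_i,j_e)=d(o_i,k_{i,e})$ for $e=0,1$. By \eqref{eq:proper} and \eqref{eq:depth}, both $Y(t)$ and $Y(s_i)$ lie in $B(o_i,R)$.

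Let $u'$ be $u_{i,e}$ with its last letter removed. Then $A_{i,e}\Subset U_{u'}$, and $B(o_i,R)\subset U_{u'}^*$ because $\rho>R+C$. By Lemma~\ref{lem:const} we have $d(z,j_e)=d(z,k_{i,e})$ for all $z\in B(o_i,R)$. Thus $f_t=f_{s_i}$ on this ball, and $Y(t)=Y(s_i)$.

\subsection{Verification of (3)}
Let $\gamma\in\Phi$, let $p=(i,e)$, and suppose that $\gamma k_q$ is a halfspace of $X_i$. For $x\in Q_i$ consider the number $\Delta_{\gamma k_q}(x_{2e+1},x_{2e+2})$.

If $\gamma\zeta_q\ne\zeta_p$, it is $0$ by (i). Otherwise $q=p$, and $\gamma$ fixes $\xi_p$ and $\eta_p$ by (ii). Then $\gamma k_p$ contains $\xi_p$ but not $\eta_p$, and the number is $1$ since $\gamma k_p\in E_i$.

Hence, for $t=\gamma s_{i'}$, the second product in \eqref{eq:pair} vanishes and the first is $0$ or $1$. It is $1$ for $\gamma=1$. This proves (3) and the equality $w(s_i)=1$. \qed

\section{Proof of Proposition~\ref{prop:cycles}}\label{sec:pfcycles}

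Let $(Z_n)$ be the simple random walk on the $1$-skeleton of $X_i$, and let $P$ be its transition matrix. We need two lemmas. The proof of the first adapts the classical last-visit argument for the range of a random walk.

\begin{lem}\label{lem:trap}
For every halfspace $h$ of $X_i$ and every $\eps>0$, there is a vertex from which the walk stays in $h$ forever with probability at least $1-\eps$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:move}, the graph $X_i$ is quasi-isometric to a non-amenable group. Its degrees are bounded, so $P^n(x,y)\le C'\lambda^n$ for some $C'$ and some $\lambda<1$ (\cite[\S\S4, 10, 12]{Wo}). Balls grow at most exponentially. Hence the expectation of $d(Z_0,Z_n)$ is at least $cn$ for some $c>0$ and all large $n$.

For an oriented edge, consider the probability that the walk started at its endpoint does not cross the hyperplane of the edge in its first $m$ steps. Let $p_m$ be the maximum of these probabilities over the finitely many orbits of oriented edges. Each hyperplane separating $Z_0$ from $Z_n$ is crossed for a last time during the first $n$ steps, and each step crosses one hyperplane. So $cn\le p_0+\dots+p_{n-1}$, and $p_m$ does not tend to zero.

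Thus there is a halfspace $k$ such that the probability $g(y)$ of staying in $k$ forever, starting from $y$, is positive for some $y$. By the Markov property,
\[
g(y)\le\mathrm{Prob}_y(Z_0,\dots,Z_m\in k)\cdot\sup g .
\]
Letting $m\to\infty$ gives $\sup g=1$. The claim follows, because $h$ contains a translate of $k$.
\end{proof}

The second lemma is the analogue for graphs of a theorem of Kaimanovich \cite{Ka}. We include a proof.

\begin{lem}\label{lem:biharm}
Let $\Lambda$ act properly and cocompactly on $X_i$. Let $b$ be a bounded $\Lambda$-invariant function on $X_i\times X_i$ which is $P$-harmonic in each variable. Then $b(x,y)=b(x,x)$ for all $x,y$.
\end{lem}
\begin{proof}
For an invariant function $f$ on edge paths $z=(z_0,\dots,z_n)$ with $n\ge1$, put
\[
[f]=\sum_{x\in\Lambda\backslash X_i}\frac{\deg x}{|\Lambda_x|}\,\mathbb E_xf(Z_0,\dots,Z_n)
=\sum_{z\bmod\Lambda}\frac{f(z)}{|\Lambda_z|}\prod_{0<m<n}\frac1{\deg z_m},
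\]
where $\Lambda_x$ and $\Lambda_z$ are the stabilizers. Let $D_n(z_0,\dots,z_{n+1})=b(z_0,z_{n+1})-b(z_0,z_n)$. These are the increments of the bounded martingale $b(Z_0,Z_n)$. So $\sum_n[D_n^2]<\infty$.

By harmonicity in the first variable, $D_n(z_0,\dots,z_{n+1})$ is the average of $D_{n+1}(z_{-1},z_0,\dots,z_{n+1})$ over the neighbors $z_{-1}$ of $z_0$. Convexity and the second expression for $[f]$ give $[D_n^2]\le[D_{n+1}^2]$. A summable non-decreasing sequence of non-negative numbers is zero. So $D_n=0$ for all $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cycles}]
Apply Lemma~\ref{lem:trap}, with $\eps/(4r)$ in place of $\eps$, to each of the four halfspaces of each box $Q_i$. We obtain vertices $x^i_1,\dots,x^i_4$. Put $M_N=N^{-1}\sum_{n=0}^{N-1}P^n$, and let $\mu_N$ be the product of the measures $M_N(x^i_m,\cdot)$ for $i\in I$ and $1\le m\le4$. Then (1) and (2) hold.

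We prove (3). The chain $\tau_N$ is the shuffle product of the chains $\tau^i_N=\int\tau(x^i)\,d\mu_N(x)$. By the Leibniz rule it suffices to treat, for a fixed $i\in I$, the term of $\sigma\times\partial\tau_N$ in which $\tau^i_N$ is replaced by its boundary.

For $x,y\in X_i$, consider the $1$-chain
\[
e_N(x,y)=\sum_{x',y'}M_N(x,x')M_N(y,y')\,(x',y').
\]
Let $b_N(x,y)$ be the value of $\beta$ on the product obtained from $\sigma\times\tau_N$ by replacing $\tau_N^i$ with $e_N(x,y)$. By \eqref{eq:bdry}, the value of $\beta$ on the term in question is, up to sign,
\begin{equation}\label{eq:dd}
b_N(x^i_1,x^i_3)-b_N(x^i_2,x^i_3)-b_N(x^i_1,x^i_4)+b_N(x^i_2,x^i_4).
\end{equation}

The functions $b_N$ are uniformly bounded. They are invariant under the group $\Lambda$ of elements of $\Gamma_0$ which fix the vertices of $\sigma$ and the vertices $x^{i'}_m$ for $i'\ne i$. This group acts properly and cocompactly on $X_i$. Each row of $PM_N-M_N$ has $\ell^1$-norm at most $2/N$. Hence any pointwise limit of a subsequence of $(b_N)$ is harmonic in each variable. By Lemma~\ref{lem:biharm}, the expression \eqref{eq:dd} tends to zero along that subsequence. Every subsequence of $(b_N)$ has a pointwise convergent subsequence, so \eqref{eq:dd} tends to zero.
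\end{proof}

\end{document}
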